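\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\pa{\partial}
\def\CO{{\mathcal O}}
\def\CP{{\mathcal P}}
\def\CM{{\mathcal M}}
\def\eps{\varepsilon}
\def\id{{\rm id}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\renewcommand{\Im}{{\rm Im}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Invariant circles for twist maps\\ with fewer than three derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact symplectic $C^r$ perturbations of the integrable twist map of the annulus. An invariant circle with a prescribed rotation number can be destroyed as soon as $r<3$, and the usual KAM theorems stop there. We show that invariant circles still fill most of the annulus for every $r>5/2$. This exponent is optimal: for $r<5/2$, the invariant circles of a generic standard-like map cover a set of zero area. The proof uses a family of approximating maps that are holomorphic in narrow strips, and a square-root cancellation for Birkhoff sums along most of their invariant circles.
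\end{abstract}

\section{Introduction}

In plasma and accelerator physics, long-time confinement is governed by the invariant circles of an area-preserving map, because no orbit can cross them. The basic model is the standard-like map
\be\label{std}
(x,y)\longmapsto \big(x+y+V'(x),\;y+V'(x)\big),
\ee
with $V$ small and $1$-periodic. According to Chirikov's rule \cite{Ch}, the Fourier coefficient $\widehat V_q$ opens a resonance zone of width about $|\widehat V_q|^{1/2}$ around each rotation number $p/q$, and circles survive where these zones do not overlap. The zones with $K\leq q\leq 2K$ have a total width of order
$$
K\sum_{K\leq q\leq 2K}|\widehat V_q|^{1/2}.
$$
If $V\in C^s$, one coefficient can be as large as $K^{-s}$. Inserting this bound in every term gives $K^{2-s/2}$, which is small when $s>4$, that is, when the map is of class $C^r$ with $r=s-1>3$.

However, Parseval's identity prevents all the coefficients from being that large, and it bounds the total width by $\CO(K^{7/4-s/2})$. This suggests that most circles should survive for $r>5/2$. The computation is only heuristic. The coefficients that really matter are taken in the angle variable of the circle, and this variable depends on the rotation number in an irregular way.

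In the mathematical literature, the smoothness needed in the twist theorem has been studied since Moser's proof \cite{Mo1}, which required $r=333$. R\"ussmann \cite{Ru1} lowered this to $r=5$. Later work reached $r>3$ \cite{Mo2,He1,Ru3}, and Herman \cite{He2} obtained $r=3$ for rotation numbers of constant type. The positive measure statement goes back, in finite smoothness, to Lazutkin and P\"oschel \cite{La,Po1}. Its best Hamiltonian version \cite{Bo} corresponds to $r>3$. P\"oschel \cite{Po2} has also shown, for flows on a torus and a fixed frequency, that suitable Fourier norms allow one to go slightly beyond the usual classes.

In the opposite direction, Takens \cite{Ta} gave a counterexample for $r=1$. Herman \cite{He1} proved that a circle with a given rotation number can be destroyed if $r<3$, and that all circles can be destroyed at once if $r<2$ (see \cite{ChWa} for higher dimensions). For $2\leq r<3$ it has, to our knowledge, remained open whether invariant circles must cover a set of positive area, and even whether one of them must exist.

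We prove that the threshold for positive area is $r=5/2$. Above it, invariant circles fill almost all of the annulus. Below it, they generically have zero area.

The construction follows the scheme by which Martinez, Ramond and Sj\"ostrand \cite{MRS} define resonances for non-analytic potentials. One replaces the rough system by approximants that are holomorphic in a complex neighbourhood of small width $\mu$. One shows that a finite-scale property passes from each width to a much smaller one, with losses that are powers of $\mu$. The object sought is then obtained as a limit. In KAM theory, analytic smoothing is due to Moser \cite{Mo2} (see also \cite{Sa}), and it is normally applied to one frequency at a time. Here we carry the whole family of circles from one width to the next. Holomorphy at a given width shows that the \emph{later} increments of the perturbation have Birkhoff sums of square-root size along most circles. This gains half a derivative, much as in the velocity averaging lemmas \cite{GLPS}.

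We also borrow the Lagrangian form of Newton's method from \cite{SaZe,LeMo}. For optimality, we combine the conjugate point criterion of converse KAM theory \cite{MaPe} with an estimate of Wegner type \cite{We}.

Section \ref{sec-res} contains the statements, and Section \ref{sec-ex} two situations where they apply. Sections \ref{sec-prel} and \ref{sec-newton} provide the analytic tools. The four theorems are proved in Sections \ref{sec-comp} to \ref{sec-opt}, the main new estimate being in Section \ref{sec-pers}. Two computations are postponed to the Appendix.

\section{Notations and Main Results}\label{sec-res}

We set $\T=\R/\Z$, and we write $|t|_\T$ for the distance from $t$ to $\Z$. Consider a generating function
$$
S(x,x')=\tfrac12(x'-x)^2+W(x,x'),\qquad W(x+1,x'+1)=W(x,x'),
$$
where $W$ is real and small in the H\"older space $C^s(\R^2)$, $s\geq2$. The relations $y=-\pa_1S(x,x')$, $y'=\pa_2S(x,x')$ define an exact symplectic map $T_W:(x,y)\mapsto(x',y')$ of $\T\times\R$, of class $C^r$ with $r=s-1$. Its orbits correspond to the solutions of
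\be\label{EL}
\pa_2S(x_{l-1},x_l)+\pa_1S(x_l,x_{l+1})=0 .
\ee
An \emph{invariant circle} is an invariant simple closed curve that is not homotopic to a point.

Given $\omega\in\R$, we write $F^\pm=F(\cdot\pm\omega)$ and $\nabla F=F^+-F$. Let $u$ be an increasing diffeomorphism of $\R$ with $u-\id$ periodic, and suppose that
$$
E_S(u):=\pa_1S(u,u^+)+\pa_2S(u^-,u)=0 .
$$
Put $f=u(u^{-1}+\omega)$. Then the graph $y=-\pa_1S(x,f(x))$ is an invariant circle, on which the map is conjugate by $u$ to the rotation by $\omega$. We denote by $\Pi_\rho$ the strip $\{|\Im\theta|<\rho\}$ and by $\|\cdot\|_\rho$ the supremum norm on it. A holomorphic function is called real if it is real on real points.

Up to Section \ref{sec-lim}, we suppose $s=\frac72+3\alpha$ with $0<\alpha<\frac16$. We choose $\eps>0$ small in terms of $\alpha$, then $K_0$ large in terms of $\eps$, and we assume
$$
\|W\|_{C^s}\leq K_0^{-10}.
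$$
We set
$$
K_n=K_0^{(1+\eps)^n},\qquad \mu_n=K_n^{-1},\qquad \gamma=K_0^{-\eps},\qquad \tau=1+\eps,\qquad \delta=K_0^{-\alpha/5},
$$
$$
\Omega_0=\{\omega\in[0,1]\;;\;|k\omega|_\T\geq\gamma|k|^{-\tau}\mbox{ for all }k\in\Z\setminus\{0\}\}.
$$
The set $\Omega_0$ is compact, and $|\Omega_0|\geq1-C\gamma$. Constants $C,c>0$ depend only on $s$ and $\eps$. In an exponent, $\CO(\eps)$ stands for a quantity bounded by an absolute multiple of $\eps$. For each fixed $C$ and $K_0$ large, one has $C^{n+1}\leq K_n^\eps$ for all $n\geq0$.

In Section \ref{sec-prel} we construct entire generating functions $S_n$ converging to $S$, with $S_0=\frac12(x'-x)^2$. For $\omega\in\Omega_0$, we introduce the following property.

\medskip
\noindent$\CP_n(\omega)$: \quad{\sl There are real periodic functions $w_0,\dots,w_{n-1}$, with $w_m$ holomorphic in $\Pi_{\mu_{m+1}}$, such that the functions $u_0=\id$, $u_{m+1}=u_m\circ(\id+w_m)$ satisfy, for all $m<n$,}
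$$
\left\{\begin{array}{l}
E_{S_{m+1}}(u_{m+1})=0;\\[3pt]
\|\nabla w_m\|_{\mu_{m+1}}\leq K_m^{-2-\alpha};\\[3pt]
K_m\|w_m\|_{\mu_{m+1}}+\|w_m'\|_{\mu_{m+1}}\leq K_m^{-\alpha}.
\end{array}\right.
$$

Put $f_m=u_m(u_m^{-1}+\omega)$. We write $u_{m,\omega}$, $f_{m,\omega}$ when the frequency has to be shown. At the point $x=u_m(\theta+w_m(\theta))$, the values $f_{m+1}(x)$ and $f_m(x)$ are those of $u_m$ at two points that differ by $\nabla w_m(\theta)$. Hence $\CP_n(\omega)$ implies, for $m\leq n$,
\be\label{cons}
\|u_m'-1\|_{\mu_m}\leq\delta,\qquad \sup_\R|f_n-f_m|\leq CK_m^{-2-\alpha}.
\ee

Our first result compares the circles attached to different frequencies.

\begin{thm}\sl\label{Th1}
Suppose that $\CP_n(\omega)$ and $\CP_n(\widetilde\omega)$ hold. Then, for all $x\in\R$,
$$
|f_{n,\widetilde\omega}(x)-f_{n,\omega}(x)-(\widetilde\omega-\omega)|\leq C\delta\,|\widetilde\omega-\omega| .
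$$
\end{thm}

With its help, we show that the property passes to the next width for most frequencies.

\begin{thm}\sl\label{Th2}
Suppose that $\CP_n$ holds on a compact set $\Omega_n\subset\Omega_0$. Then $\CP_{n+1}$ holds, with the same $w_0,\dots,w_{n-1}$, on a compact set $\Omega_{n+1}\subset\Omega_n$ such that
$$
|\Omega_n\setminus\Omega_{n+1}|\leq K_n^{-\eps/2}.
$$
\end{thm}

In the limit, we obtain the invariant circles of $T_W$.

\begin{thm}\sl\label{Th3}
Let $r>5/2$ and $s=r+1$. There are $c,C>0$ with the following property. If $\|W\|_{C^s}$ is small enough, there is a compact set $\Omega\subset[0,1]$ with
$$
|\Omega|\geq1-C\|W\|_{C^s}^c,
$$
such that, for each $\omega\in\Omega$, the map $T_W$ has an invariant $C^1$ graph on which it is $C^1$-conjugate to the rotation by $\omega$. These circles cover a subset of $\T\times[0,1]$ of area at least $1-C\|W\|_{C^s}^c$.
\end{thm}

The last result shows that the exponent cannot be lowered.

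\begin{thm}\sl\label{Th4}
Let $1\leq r<5/2$. For all $V$ in a dense $G_\delta$ subset of $C^{r+1}(\T)$, the union of the invariant circles of the map (\ref{std}) has zero area. In particular, this happens for maps arbitrarily $C^r$-close to $T_0$.
\end{thm}

\begin{rem}\sl
For $r<3$ the set $\Omega$ has to depend on $W$, by Herman's counterexamples.
\end{rem}

\begin{rem}\sl
We do not decide the endpoint $r=5/2$. Nor do we decide whether some circle must survive when $2\leq r<5/2$. Theorem \ref{Th3} is proved for exact symplectic maps, and not under the weaker intersection property used in \cite{Mo1}.
\end{rem}

\section{Two examples}\label{sec-ex}

\subsection{Maps of a bounded annulus}

Let $F$ be an exact symplectic embedding of $\T\times[-2,3]$ into $\T\times\R$, which is $C^r$-close to $T_0(x,y)=(x+y,y)$ for some $r>5/2$. On $\{-1\leq x'-x\leq2\}$, the form $y'dx'-y\,dx$ is the differential of a function $\frac12(x'-x)^2+W$, with $W$ periodic and small in $C^{r+1}$. Multiply $W$ by a cut-off in $x'-x$ that equals $1$ on $[-\frac12,\frac32]$. The circles of Theorem \ref{Th3} lie where the cut-off equals $1$, so they are invariant under $F$.

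\subsection{The Frenkel--Kontorova chain}

When $W=V(x)$, the map $T_W$ is (\ref{std}), and (\ref{EL}) is the equilibrium equation of a harmonic chain in the periodic potential $V$. An invariant circle gives a sliding family of ground states $x_l=u(\theta+l\omega)$. By Theorem \ref{Th3}, the chain slides for most mean spacings $\omega$ when $V$ is small in $C^s$ with $s>7/2$. This applies, for instance, to
$$
V(x)=\lambda\sum_{j\geq0}2^{-js}\cos(2\pi2^jx),\qquad \tfrac72<s<4,
$$
with $\lambda$ small, although the corresponding map is not $C^3$.

\section{Preliminaries}\label{sec-prel}

Take a real Schwartz function $\varphi$ on $\R^2$ whose Fourier transform equals $1$ near $0$ and is supported in the unit ball. We set
$$
S_{n+1}=S_0+W*\big(K_n^2\varphi(K_n\cdot)\big),\qquad W_n=S_{n+1}-S_n,\qquad b_n=K_0^{-3}K_n^{-s+4\eps}.
$$
We say that a generating function $S$ satisfies $(H_\mu)$ if it is real and holomorphic for $|\Im x|,|\Im x'|<3\mu$, and if, on that set,
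$$
|\pa_1\pa_2S+1|\leq\delta,\qquad |\pa^\beta S|\leq1\quad(|\beta|=3).
$$

\begin{lem}\sl\label{lem-app}
For $|\Im x|,|\Im x'|\leq3\mu_n$ and $|\beta|\leq3$, one has $|\pa^\beta W_n|\leq CK_n^{|\beta|}b_n$. Both $S_n$ and $S_{n+1}$ satisfy $(H_{\mu_n})$, and $S_n-S\to0$ in $C^3(\R^2)$.
\end{lem}
\begin{proof}
The moments of positive order of $\varphi$ vanish. By Taylor's formula, $|S-S_{n+1}|\leq CK_n^{-s}\|W\|_{C^s}$ on $\R^2$, and therefore $|W_n|\leq Cb_n$ there. The Fourier transform of $W_n$ is supported in the ball of radius $K_n$, so Bernstein's inequalities give the first assertion. The others follow by summation, since $\sum_nK_n^3b_n\leq CK_0^{-3}$.
\end{proof}

From now on, $\omega\in\Omega_0$. If $F$ is periodic, holomorphic and of mean zero, let $G$ be the solution of mean zero of $\nabla G=F$, and put
$$
[F]_\rho:=\|G\|_\rho .
$$
We shall measure all errors in this norm. Note that $[\nabla G]_\rho\leq2\|G\|_\rho$ for every periodic $G$. The next estimate is due to R\"ussmann \cite{Ru2}, and its proof is recalled in the Appendix.

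\begin{lem}\sl\label{lem-rus}
For $0<\sigma<\rho\leq1$, one has $[F]_{\rho-\sigma}\leq C\gamma^{-1}\sigma^{-\tau}\|F\|_\rho$.
\end{lem}

The norm $[\cdot]$ is stable under changes of variable that vary slowly along the orbits.

\begin{lem}\sl\label{lem-chg}
Let $0<2\sigma<\rho\leq\frac12$, and let $v=\id+w$, with $w$ real, periodic, and such that
$$
\|w\|_\rho\leq\sigma,\qquad\|\nabla w\|_\rho\leq\gamma\sigma^{\tau+1}.
$$
\begin{itemize}
\item[(i)] If $G,R$ are periodic and $H=v'(\nabla G+R)$ has mean zero, then
$$
[H]_{\rho-2\sigma}\leq C\big(\|G\|_\rho+\gamma^{-1}\sigma^{-\tau}\|R\|_\rho\big).
$$
\item[(ii)] If $F$ has mean zero, then $[v'\,F\circ v]_{\rho-2\sigma}\leq C[F]_{\rho+2\sigma}$.
\end{itemize}
\end{lem}
\begin{proof}
On $\Pi_{\rho-\sigma}$ we have $|v'|\leq2$ and $|\nabla v'|\leq\gamma\sigma^\tau$. We write
$$
H=\nabla(v'G)+\big(v'R-G^+\nabla v'\big).
$$
The last bracket has mean zero, and Lemma \ref{lem-rus} applied to it gives (i).

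For (ii), let $F=\nabla G_0$ with $\|G_0\|_{\rho+2\sigma}=[F]_{\rho+2\sigma}$. Then $F\circ v=\nabla(G_0\circ v)+R$, where $R=G_0(v+\omega)-G_0(v^+)$. Since $v^+=v+\omega+\nabla w$, Cauchy's estimate gives $\|R\|_\rho\leq\gamma\sigma^\tau[F]_{\rho+2\sigma}$. Now apply (i).
\end{proof}

To $S$ and $u$ we associate
$$
e(u)=u'E_S(u),\qquad a=-u'\,(u')^+\,\pa_1\pa_2S(u,u^+).
$$
The function $e(u)$ has mean zero, because
\be\label{mean}
e(u)=\big(S(u,u^+)\big)'-(p-p^-),\qquad p=(u')^+\,\pa_2S(u,u^+).
\ee
The following expansion is checked in the Appendix.

\begin{lem}\sl\label{lem-tay}
Suppose that $S$ satisfies $(H_\mu)$, and that $u$ is real with $\|u'-1\|_\rho\leq\frac18$, where $\rho\leq2\mu$. Let $\rho'<\rho$ and $M=1+\|u''\|_{\rho'}$. For $\theta_-,\theta,\theta_+\in\Pi_{\rho'}$, put $d=\theta_+-\theta-\omega$ and $d_-=\theta-\theta_--\omega$. Then
\begin{multline*}
u'(\theta)\Big(\pa_1S\big(u(\theta),u(\theta_+)\big)+\pa_2S\big(u(\theta_-),u(\theta)\big)\Big)\\
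=e(u)(\theta)-a(\theta)d+a(\theta_-)d_-+\CO\big(M(|d|^2+|d_-|^2)\big).
\end{multline*}
\end{lem}

\section{The Newton scheme}\label{sec-newton}

Here we show that an approximate solution can be corrected as soon as its error is small in the norm $[\cdot]$.

\begin{prop}\sl\label{prop-kam}
Suppose that $S$ satisfies $(H_\mu)$ with $\mu\leq\frac14$, that $u$ is real with $\|u'-1\|_{2\mu}\leq\frac1{10}$, and that
$$
[e(u)]_{2\mu}\leq\lambda\leq c\gamma\mu^{\tau+1},
$$
with $c$ small enough. Then there is a real periodic $w$ such that $E_S(u\circ(\id+w))=0$, and
$$
\|\nabla w\|_\mu\leq C\lambda,\qquad \mu^{-1}\|w\|_\mu+\|w'\|_\mu\leq C\gamma^{-1}\mu^{-\tau-1}\lambda .
$$
\end{prop}
\begin{proof}
We first describe one step. Let $\mu\leq\rho-5\sigma<\rho\leq2\mu$, and assume that
$$
\|u'-1\|_\rho\leq\tfrac18,\qquad [e(u)]_\rho\leq\lambda,\qquad t:=\gamma^{-1}\sigma^{-\tau-1}\lambda\ \mbox{ is small}.
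$$
Then $\|a-1\|_\rho\leq\frac12$, and $e(u)=g-g^-$ with $g$ real and $\|g\|_\rho\leq\lambda$. Choose the real constant $g_0$ so that $(g+g_0)/a$ has mean zero. Since $a>0$ on $\R$, we have $|g_0|\leq\lambda$. Let $w$ be the solution of mean zero of
$$
a\nabla w=g+g_0 .
$$
By Lemma \ref{lem-rus} and Cauchy's estimate,
$$
\|\nabla w\|_\rho\leq4\lambda,\qquad \|w\|_{\rho-\sigma}\leq Ct\sigma\leq\sigma,\qquad\|w'\|_{\rho-2\sigma}\leq Ct .
$$

Put $v=\id+w$. On $\Pi_{\rho-3\sigma}$ we apply Lemma \ref{lem-tay} to the points $v^-,v,v^+$, with $M\leq C/\sigma$. We also have
$$
e(u)\circ v=g\circ v-(g\circ v)^-+\CO(\lambda^2/\sigma).
$$
Together, these give
$$
e(u\circ v)=v'(G-G^-+R),\qquad \|R\|_{\rho-3\sigma}\leq C\lambda^2/\sigma,
$$
where
$$
G=g\circ v+g_0-(a\circ v)\nabla w=(g\circ v-g)-(a\circ v-a)\nabla w .
$$
The second expression shows that $\|G\|_{\rho-3\sigma}\leq Ct\lambda$. Hence, by Lemma \ref{lem-chg}(i),
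$$
[e(u\circ v)]_{\rho-5\sigma}\leq Ct\lambda .
$$

We iterate this step with $\rho_0=2\mu$, $\sigma_j=2^{-j}\mu/10$ and $\rho_{j+1}=\rho_j-5\sigma_j$. The corresponding quantities satisfy $\lambda_{j+1}=Ct_j\lambda_j$ and $t_{j+1}\leq Ct_j^2$. Thus $\sum t_j\leq2t_0$ and $\sum\lambda_j\leq2\lambda$, and the bound $\frac18$ on the derivative is preserved.

The compositions $V_j=v_0\circ\dots\circ v_{j-1}$ converge on $\Pi_\mu$ to a function $\id+w$, with $\mu^{-1}\|w\|_\mu+\|w'\|_\mu\leq Ct_0$. Moreover,
$$
\nabla V_{j+1}-\omega=(\nabla V_j-\omega)\circ v_j+\big(V_j(v_j^+)-V_j(v_j+\omega)\big),
$$
and the last bracket is $\CO(\lambda_j)$. This gives $\|\nabla w\|_\mu\leq C\lambda$. Finally, $\|e(u\circ V_j)\|_\mu\leq2\lambda_j\to0$, so the limit is an exact solution.
\end{proof}

\section{Proof of Theorem 2.1}\label{sec-comp}

\subsection{The orbits near an analytic circle}

\begin{lem}\sl\label{lem-orb}
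Suppose that $\CP_m(\omega)$ holds, and write $u=u_m$, $\mu=\mu_m$. Let $J\geq1$ be an integer, $\theta_0\in\R$, and $d_0\in\C$ with $|d_0|\leq\mu/(10J)$. Then equation (\ref{EL}) for $S_m$ has a solution $x_l=u(\theta_l)$, holomorphic in $d_0$, such that the numbers $d_l=\theta_{l+1}-\theta_l-\omega$ satisfy
$$
|d_l-d_0|\leq C\delta|d_0|,\qquad |l|\leq J .
$$
For real $d_0$, it is the real orbit with these initial data.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem-tay} in $\Pi_{\mu/2}$. There $e(u)=0$, $a=1+\CO(\delta)$ and $M\leq C\delta/\mu$. With $I_l=a(\theta_l)d_l$, equation (\ref{EL}) becomes
$$
I_l-I_{l-1}=\CO\big(\delta\mu^{-1}(|d_l|^2+|d_{l-1}|^2)\big).
$$
Let $1\leq l\leq J$, and suppose that $|d_i|\leq2|d_0|$ for $0\leq i<l$. Then $|\Im\theta_l|$ and $|d_{l-1}|$ are at most $\mu/5$. By Rouch\'e's theorem, the equation has exactly one root $d_l$ in the disc of radius $\mu/4$. This root is holomorphic in the data, is real for real data, and is $\CO(|d_{l-1}|)$. Summing, we obtain
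$$
|I_l-I_0|\leq C\delta J|d_0|^2/\mu\leq C\delta|d_0| .
$$
This gives the estimate at index $l$ and continues the induction. Negative indices are treated in the same way.
\end{proof}

\subsection{Using Dirichlet's theorem}

We argue by induction on $n$, the case $n=0$ being obvious. A tilde marks the objects attached to $\widetilde\omega$. We may assume that $\Delta:=|\widetilde\omega-\omega|>0$.

Let $m$ be the largest integer in $[1,n]$ with $\Delta\leq K_m^{-2-\alpha/2}$, and put $m=0$ if there is none. If $m<n$, then $\Delta>K_{m+1}^{-2-\alpha/2}$, and (\ref{cons}) gives
$$
|f_n-f_m|+|\widetilde f_n-\widetilde f_m|\leq\delta\Delta .
$$
So it is enough to prove the estimate at level $m$, with a constant that does not depend on the induction. We may suppose $m\geq1$, and we write $K=K_m$.

The induction hypothesis at level $m-1$, together with (\ref{cons}), gives $|\widetilde f_m-f_m|\leq3K^{-2-\alpha/2}$. Fix $x=u_m(\theta_0)$, and define $d_0$ by
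$$
\widetilde f_m(x)=u_m(\theta_0+\omega+d_0).
$$
Then $\widetilde f_m(x)-f_m(x)=(1+\CO(\delta))d_0$, so $|d_0|\leq4K^{-2-\alpha/2}$. Also $d_0\neq0$, since otherwise the two orbits, and hence their rotation numbers, would coincide.

Let $Q=\lfloor(10K|d_0|)^{-1}\rfloor$. By Dirichlet's theorem, there are integers $p$ and $1\leq q\leq Q$ with $|q\omega-p|\leq1/Q$. Since $\omega\in\Omega_0$, we have $q\geq(\gamma Q)^{1/\tau}$, and therefore
$$
\frac1{qQ}\leq\gamma^{-1}Q^{-2+\eps}\leq CK^2|d_0|^{2-\eps}\leq|d_0| .
$$
We now compute $\widetilde f_m^{\,q}(x)-x-p$ in two ways: by means of $\widetilde u_m$, and by Lemma \ref{lem-orb} with $J=Q$. This gives
$$
(1+\CO(\delta))(q\widetilde\omega-p)=(1+\CO(\delta))\big(q\omega-p+qd_0+\CO(\delta q|d_0|)\big).
$$
It follows that
$$
\widetilde\omega-\omega=d_0+\CO\big(\delta(|d_0|+(qQ)^{-1})\big)=(1+\CO(\delta))d_0,
$$
and Theorem \ref{Th1} is proved.

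\section{Proof of Theorem 2.2}\label{sec-pers}

Let $P_\kappa$ be the Fourier multiplier on $\T$ with symbol $\chi_1(k/\kappa)$, where $\chi_1$ is smooth and even, equals $1$ on $[-\frac12,\frac12]$, and vanishes outside $[-1,1]$. These operators are uniformly bounded on $L^\infty$. We set
$$
\kappa_m=K_m^{1+\eps/2},\qquad\Delta_m=P_{\kappa_{m+1}}-P_{\kappa_m}.
$$
We shall restrict the increment $W_n$ to a circle and cut it into the frequency bands $\Delta_m$. The $m$-th band is studied on the circles of $S_m$, which are holomorphic on a scale much larger than its wavelength. The central estimate is the following.

\begin{prop}\sl\label{prop-key}
Let $m<n$, and for $\omega\in\Omega_n$ put $\phi_\omega=\Delta_m\big(W_n(\cdot,f_{m,\omega}(\cdot))\big)$. There is an open set $B_m\subset\R$ with $|B_m|\leq CK_n^{-\eps}$ such that, for $\omega\in\Omega_n\setminus B_m$,
$$
[(\phi_\omega\circ u_{m,\omega})']_{3\mu_{m+2}}\leq K_n^{3/2+\CO(\eps)}b_n .
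$$
\end{prop}

It is proved in the next three subsections. There we fix $m<n$, and we write $K=K_m$, $\mu=\mu_m$, $b=b_n$, $u_\omega=u_{m,\omega}$, $f_\omega=f_{m,\omega}$.

\subsection{The tubes around the circles}

The function $\phi_\omega$ is a real trigonometric polynomial with spectrum in $\kappa_m/2\leq|k|\leq\kappa_{m+1}$. By Lemma \ref{lem-app} and Theorem \ref{Th1},
\be\label{lipphi}
\|\phi_\omega\|_\infty\leq Cb,\qquad\|\phi_\omega-\phi_{\widetilde\omega}\|_\infty\leq CK_nb\,|\omega-\widetilde\omega| .
\ee
We use $(x_0,x_1)$ as coordinates on the annulus. The map generated by $S_m$ is then $T:(x_0,x_1)\mapsto(x_1,x_2)$, and it preserves the area $dA=-\pa_1\pa_2S_m\,dx_0dx_1$. We set
$$
N_\omega(\eta)=\{|x_1-f_\omega(x_0)|\leq\eta\},\qquad\Sigma_J\phi=\sum_{l=0}^{J-1}\phi(x_l),\qquad\eta_J=\frac{\mu}{100J},
$$
and
$$
\mathcal A(J)=\sup_X\sum_{\omega\in X}\int_{N_\omega(\eta_J)}|\Sigma_J\phi_\omega|^2\,dA,
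$$
where $X$ runs over the $\eta_J$-separated subsets of $\Omega_n$. Clearly $\mathcal A(1)\leq Cb^2$. Our aim is to show that $\mathcal A(J)\leq CJB$, where
$$
B:=K_n\mu\,b^2\geq b^2 .
$$

\begin{lem}\sl\label{lem-ref}
If $0<\eta\leq\eta_J/10$ and $X\subset\Omega_n$ is $\eta$-separated, then
$$
\sum_{\omega\in X}\int_{N_\omega(4\eta)}|\Sigma_J\phi_\omega|^2\,dA\leq C(\mathcal A(J)+JB).
$$
\end{lem}
\begin{proof}
By Theorem \ref{Th1}, the ratio $|f_\omega-f_{\widetilde\omega}|/|\omega-\widetilde\omega|$ lies between $0.9$ and $1.1$ at every point. So the tubes $N_\omega(4\eta)$, $\omega\in X$, have bounded overlap and bounded total area.

Let $X'$ be a maximal $\eta_J/2$-separated subset of $X$. It is the union of two $\eta_J$-separated sets. Each $\omega\in X$ is within $\eta_J/2$ of some $\omega'\in X'$, and then $N_\omega(4\eta)\subset N_{\omega'}(\eta_J)$. By (\ref{lipphi}),
$$
|\Sigma_J(\phi_\omega-\phi_{\omega'})|^2\leq Cb^2\min(J,K_n\mu)^2\leq CJB .
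$$
Replacing $\phi_\omega$ by $\phi_{\omega'}$ and summing, we obtain the result.
\end{proof}

\subsection{Using the non-stationary phase}

Let $L=\lfloor K^{\eps/4}\rfloor\geq10$.

\begin{lem}\sl\label{lem-orth}
If $LJ\leq K^2$, then $\mathcal A(LJ)\leq CL(\mathcal A(J)+JB)$.
\end{lem}
\begin{proof}
Put $\eta=\eta_{LJ}$, fix $\omega\in\Omega_n$, and drop it from the notation. Take $\chi_0\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and let
$$
\chi=\chi_0\big((x_1-f(x_0))/\eta\big).
$$
We claim that, for $0\leq l<l'<LJ$ with $t:=l'-l\geq J$,
\be\label{corr}
\Big|\int\chi\,\phi(x_l)\phi(x_{l'})\,dA\Big|\leq CK^{-4}\eta b^2 .
\ee

Since $T$ preserves $dA$, the integral equals $\int(\chi\circ T^{-l})\,\phi(x_0)\phi(x_t)\,dA$. We use the coordinates $(\theta,\zeta)$ defined by
$$
x_0=u(\theta),\qquad x_1=u(\theta+\omega+\eta\zeta).
$$
Lemma \ref{lem-orb}, with $LJ$ in place of $J$, applies for complex $|\zeta|\leq10$. It shows that the integrand is supported in $|\zeta|\leq3$. It also shows that, for fixed $\theta$, the following three functions are holomorphic and uniformly bounded in $|\zeta|<10$:
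\begin{itemize}
\item the density of $\eta^{-1}dA$ with respect to $d\theta\,d\zeta$;
\item the argument of $\chi_0$ in $\chi\circ T^{-l}$, namely $\big(u(\theta_{-l}+\omega+d_{-l})-u(\theta_{-l}+\omega)\big)/\eta$;
\item the function $Z(\zeta)=\big(x_t-u(\theta+t\omega)\big)/(t\eta)$, which equals $\zeta+\CO(\delta)$.
\end{itemize}
By Cauchy's estimates, their derivatives of any fixed order are bounded on $[-4,4]$, and $Z'\geq\frac12$ there.

We expand $\phi(x_t)$ in Fourier series. The $k$-th term has the phase $2\pi kt\eta Z(\zeta)$, while $\phi(x_0)$ does not depend on $\zeta$. Moreover,
$$
|k|t\eta\geq\frac{\kappa_m\mu}{200L}\geq\frac{K^{\eps/4}}{200}.
$$
Repeated integration by parts in $\zeta$ therefore gains any power of $K$. There are at most $K^2$ terms, with coefficients $\CO(b)$, so (\ref{corr}) follows.

Now write $\Sigma_{LJ}\phi=\sum_{i=0}^{L-1}Y_i$, with $Y_i=(\Sigma_J\phi)\circ T^{iJ}$. In the square of this sum, we bound adjacent products by $2|Y_iY_{i+1}|\leq Y_i^2+Y_{i+1}^2$, and we apply (\ref{corr}) to the others. By Lemma \ref{lem-orb}, $T^{iJ}N(2\eta)\subset N(4\eta)$. Hence
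$$
\int_{N(\eta)}|\Sigma_{LJ}\phi|^2dA\leq3\sum_i\int\chi\,Y_i^2\,dA+C\eta b^2\leq3L\int_{N(4\eta)}|\Sigma_J\phi|^2dA+C\eta b^2 .
$$
It remains to sum over an $\eta$-separated set of frequencies and to apply Lemma \ref{lem-ref}.
\end{proof}

Let $\mathcal J$ be the set of powers $1,L,L^2,\dots$ that do not exceed $K^2$. Its cardinality is bounded in terms of $\eps$ only. Thus Lemma \ref{lem-orth} gives
\be\label{sqrt}
\mathcal A(J)\leq CJB,\qquad J\in\mathcal J .
\ee

\subsection{Using Parseval's identity}

For $\omega\in\Omega_n$ and $J\in\mathcal J$, put $\Phi=\phi_\omega\circ u_\omega$ and
$$
\mathcal E_J(\omega)=\int_\T\Big|\sum_{l=0}^{J-1}\Phi(\theta+l\omega)\Big|^2d\theta .
$$
Take $\eta=K^{-10}$. On $N_\omega(\eta)$, Lemma \ref{lem-orb} gives $|x_l-f_\omega^l(x_0)|\leq CJ\eta$ for $0\leq l<J$. Since $\|\phi_\omega'\|_\infty\leq K^2b$, the sum $\Sigma_J\phi_\omega$ differs by at most $b$ from its value on the circle above the same point $x_0$. By Lemma \ref{lem-ref} and (\ref{sqrt}), every $\eta$-separated set $X\subset\Omega_n$ therefore satisfies
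$$
\eta\sum_{\omega\in X}\mathcal E_J(\omega)\leq CJB .
$$
Apply this to a maximal $\eta$-separated subset of $\{\mathcal E_J>K_n^\eps JB\}$. It shows that this set is covered by open intervals of total length at most $CK_n^{-\eps}$. We let $B_m$ be the union of these intervals over $J\in\mathcal J$.

Let $\omega\in\Omega_n\setminus B_m$. If $|k\omega|_\T\leq1/(2J)$, then $|\sum_{l<J}e^{2\pi ikl\omega}|\geq2J/\pi$. Hence Parseval's identity gives
\be\label{pars}
\sum_{|k\omega|_\T\leq1/(2J)}|\widehat\Phi_k|^2\leq CK_n^\eps B/J,\qquad J\in\mathcal J .
\ee
We have to estimate
$$
[\Phi']_{3\mu_{m+2}}\leq C\sum_{k\neq0}\frac{|k|\,|\widehat\Phi_k|}{|k\omega|_\T}\,e^{6\pi|k|\mu_{m+2}} .
$$
The function $\Phi$ is $\CO(b)$ on $\Pi_{1/\kappa_{m+1}}$, and $K_{m+2}/\kappa_{m+1}\geq K^{\eps/2}$. So the terms with $|k|>K_{m+2}$ contribute $\CO(b)$.

For $|k|\leq K_{m+2}$, the exponential factor is bounded, and the points $k\omega$ are $K^{-1-\CO(\eps)}$-separated in $\T$. Each such $k\neq0$ therefore belongs to one of the shells
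$$
\frac1{2LJ}<|k\omega|_\T\leq\frac1{2J},\qquad J\in\mathcal J,
$$
and this shell contains at most $K^{1+\CO(\eps)}/J$ of them. By (\ref{pars}) and the Cauchy--Schwarz inequality, it contributes at most
$$
CK_{m+2}\,LJ\,\Big(\frac{K^{1+\CO(\eps)}}J\Big)^{1/2}\Big(\frac{K_n^\eps B}J\Big)^{1/2}\leq K\,K_n^{1/2+\CO(\eps)}\,b .
$$
The number of shells is bounded and $K\leq K_n$, so Proposition \ref{prop-key} is proved.

\subsection{Passing to the next width}

We set $\Omega_{n+1}=\Omega_n\setminus\bigcup_{m<n}B_m$. This set is compact, and
$$
|\Omega_n\setminus\Omega_{n+1}|\leq CnK_n^{-\eps}\leq K_n^{-\eps/2}.
$$
Fix $\omega\in\Omega_{n+1}$, and put
$$
\psi_m(x)=W_n(x,f_m(x))\quad(m\leq n),\qquad\mathcal N(\phi)=[(\phi\circ u_n)']_{2\mu_{n+1}} .
$$
We claim that
\be\label{claim}
\mathcal N(\psi_n)\leq K_n^{-2-3\alpha+\CO(\eps)}.
\ee

Let $\phi$ be a trigonometric polynomial. For $i<n$, Lemma \ref{lem-chg}(ii) applies to $w_i$, with $\sigma=\mu_{i+2}/4$ and $\rho=10\sigma$. It gives
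$$
[(\phi\circ u_{i+1})']_{2\mu_{i+2}}\leq C[(\phi\circ u_i)']_{3\mu_{i+2}} .
$$
Since $3\mu_{i+3}\leq2\mu_{i+2}$, we can iterate, and we find
\be\label{transp}
\mathcal N(\phi)\leq C^n\,[(\phi\circ u_m)']_{3\mu_{m+2}},\qquad m<n .
\ee
If $\phi$ has degree at most $\kappa_{m+1}$, then $\phi\circ u_m$ is $\CO(\|\phi\|_\infty)$ on $\Pi_{1/\kappa_{m+1}}$. In that case Cauchy's estimate and Lemma \ref{lem-rus} give the crude bound
\be\label{crude}
[(\phi\circ u_m)']_{3\mu_{m+2}}\leq K_m^{2+\CO(\eps)}\|\phi\|_\infty .
\ee

We now decompose
$$
\psi_n=P_{\kappa_0}\psi_n+\sum_{m<n}\Delta_m\psi_m+\sum_{m<n}\Delta_m(\psi_n-\psi_m)+(1-P_{\kappa_n})\psi_n,
$$
and we estimate the four kinds of terms.
\begin{itemize}
\item By (\ref{transp}) and (\ref{crude}) with $m=0$, or directly by Lemma \ref{lem-rus} if $n=0$,
$$
\mathcal N(P_{\kappa_0}\psi_n)\leq C^nK_0^{2+\CO(\eps)}b_n\leq K_n^{-s+\CO(\eps)}.
$$
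\item By (\ref{transp}) and Proposition \ref{prop-key},
$$
\mathcal N(\Delta_m\psi_m)\leq C^nK_n^{3/2+\CO(\eps)}b_n\leq K_n^{3/2-s+\CO(\eps)}.
$$
\item By (\ref{cons}), $\|\psi_n-\psi_m\|_\infty\leq CK_nb_nK_m^{-2-\alpha}$. So (\ref{transp}) and (\ref{crude}) give
$$
\mathcal N(\Delta_m(\psi_n-\psi_m))\leq K_n^{1-s+\CO(\eps)}.
$$
\item By (\ref{cons}), $u_n^{-1}$ maps $\Pi_{\mu_n/2}$ into $\Pi_{\mu_n}$, so $\psi_n$ is holomorphic and $\CO(b_n)$ on $\Pi_{\mu_n/2}$. Hence $(1-P_{\kappa_n})\psi_n$ is $\CO(b_nK_n\exp(-K_n^{\eps/2}/2))$ on $\Pi_{\mu_n/4}$. By Lemma \ref{lem-rus}, its contribution is at most $b_n$.
\end{itemize}
There are $2n+2$ terms, and $\frac32-s=-2-3\alpha$. This proves (\ref{claim}).

Since $E_{S_n}(u_n)=0$, formula (\ref{mean}) applied to $W_n$ gives
$$
u_n'E_{S_{n+1}}(u_n)=(\psi_n\circ u_n)'-(p-p^-),\qquad p=(u_n')^+\pa_2W_n(u_n,u_n^+),
$$
with $\|p\|_{\mu_n}\leq CK_nb_n$. Together with (\ref{claim}), this shows that
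$$
[u_n'E_{S_{n+1}}(u_n)]_{2\mu_{n+1}}\leq K_n^{-2-2\alpha}.
$$
On the other hand, $\gamma\mu_{n+1}^{\tau+1}\geq K_n^{-2-\CO(\eps)}$. So Proposition \ref{prop-kam} applies to $S_{n+1}$ and $u_n$, with $\mu=\mu_{n+1}$ and $\lambda=K_n^{-2-2\alpha}$. It provides a function $w_n$ with the bounds required in $\CP_{n+1}(\omega)$. Theorem \ref{Th2} is proved.

\section{Proof of Theorem 2.3 -- The invariant circles}\label{sec-lim}

Lowering $s$ if necessary, we may assume $s<4$. We may also assume $W\neq0$, and we take $K_0=\|W\|_{C^s}^{-1/10}$.

The property $\CP_0$ holds on $\Omega_0$. By Theorem \ref{Th2}, all the $\CP_n$ hold on the compact set $\Omega=\bigcap_n\Omega_n$, and $|\Omega|\geq1-CK_0^{-\eps/2}$.

Let $\omega\in\Omega$. On the real line, $|u_{n+1}-u_n|\leq2|w_n|$, and
$$
|u_{n+1}'-u_n'|\leq\|u_n''\|_\infty|w_n|+2|w_n'|\leq CK_n^{-\alpha}.
$$
So $u_n$ converges in $C^1$ to a function $u$ with $|u'-1|\leq\delta$. By Lemma \ref{lem-app}, $E_S(u)=0$. With $f_\omega=u(u^{-1}+\omega)$, the graph of
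$$
y_\omega(x)=-\pa_1S(x,f_\omega(x))
$$
is the required circle.

Theorem \ref{Th1} passes to the limit, and $-\pa_1\pa_2S=1+\CO(\delta)$. Hence, for each $x$, the map $\omega\mapsto y_\omega(x)$ is bi-Lipschitz on $\Omega$, with constants $1+\CO(\delta)$. Its image has measure at least $(1-C\delta)|\Omega|$, and it lies in $[-C\delta,1+C\delta]$. The union of the circles is compact, and Fubini's theorem gives the estimate on its area. Theorem \ref{Th3} is proved.

\section{Proof of Theorem 2.4 -- Optimality}\label{sec-opt}

In this section $V\in C^2(\T)$, and $T$ is the map (\ref{std}), which acts on the torus $\T^2$. The constants now depend on a bound for $\|V\|_{C^2}$, and the notations $K$, $N$, $Q$, $Y$ and $\lambda$ are given new meanings.

\subsection{The minimal orbits}

A sequence $(x_l)$ is \emph{minimal} if each of its finite segments minimizes $\sum S(x_l,x_{l+1})$ among the segments with the same ends. Let $\CM=\CM(V)\subset\T^2$ be the set of points whose orbit is minimal. We use the following facts from Aubry--Mather theory (see \cite{Ba,MaFo}).
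\begin{itemize}
\item[(M1)] The set $\CM$ is compact and invariant, and it contains the projection of every invariant circle.
\item[(M2)] Two distinct minimal sequences agree at no more than one index.
\item[(M3)] A minimal sequence has a rotation number $\omega$, and $|x_l-x_0-l\omega|\leq1$. If $\omega$ is irrational, the numbers $x_l-p$, $(l,p)\in\Z^2$, are ordered like the numbers $l\omega-p$. If $\omega$ is rational, the orbit is periodic or heteroclinic.
\end{itemize}
The points of $\CM$ with rational rotation number form a set of zero area. Indeed, heteroclinic points are not recurrent, and by (M2) each vertical contains only countably many periodic points of $\CM$.

Along a minimal orbit, the second variation
$$
Q(\psi)=\sum_l\Big((\psi_{l+1}-\psi_l)^2+V''(x_l)\psi_l^2\Big)
$$
is non-negative on finitely supported sequences. Let $Y(i,\cdot)$ be the solution of the Jacobi equation
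$$
\xi_{l+1}+\xi_{l-1}=(2+V''(x_l))\,\xi_l
$$
with $Y(i,i)=0$ and $Y(i,i+1)=1$. The non-negativity of $Q$ implies that there are no conjugate points, that is, $Y(i,j)>0$ for $j>i$.

We have $Y(0,l)=\pa x_l/\pa y_0$. For fixed $x_0$, the map $y_0\mapsto x_l$ is injective on $\CM$ by (M2). So, by (M3) and a change of variable, for $l\geq1$ and any measurable $F\geq0$ on $\T$,
\be\label{area}
\int_\CM F(x_l-x_0)\,Y(0,l)\,dx_0dy_0\leq Cl\int_\T F .
\ee

Put $\xi_l=Y(-1,l)$ and $c_l=1/(\xi_l\xi_{l+1})$, for $l\geq0$. By positivity and the Jacobi equation, $\xi_{l+1}/\xi_l$ is bounded above and below. For $0\leq i<j$, reduction of order gives $Y(i,j)=\xi_i\xi_j(c_i+\dots+c_{j-1})$, and therefore
\be\label{redu}
Y(i,j)\geq c\,\frac{c_i+\dots+c_{j-1}}{\sqrt{c_ic_{j-1}}}\geq c .
\ee
By invariance of $\CM$, we also have $\xi_l\geq c$ for all $l\geq0$.

\subsection{Using the preservation of area}

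Let $N\leq K$ be large integers. For any $z\in\T^2$, let $D(z)$ be the set of $l\in\{1,\dots,N-1\}$ such that
$$
|x_l-x_j|_\T>3/K\quad\mbox{for all }j\in\{0,\dots,N\}\setminus\{l\}.
$$
When $D(z)\neq\emptyset$, we set
$$
\lambda(z)=\inf\Big\{Q(\psi)\;;\;{\rm supp}\,\psi\subset\{1,\dots,N-1\},\ \sum_{l\in D(z)}\psi_l^2=1\Big\}.
$$

\begin{lem}\sl\label{lem-soft}
For all $z\in\CM$ outside a set of area at most $C\big(N^{-1}+(N/K)^{1/2}\log N\big)$, one has
\be\label{soft}
D(z)\neq\emptyset,\qquad0\leq\lambda(z)\leq C\,(N^{-1}\log N)^2 .
\ee
\end{lem}
\begin{proof}
Let $\mathcal G$ be the set of $z\in\CM$ such that $\xi_l\leq N^3$ for $0\leq l\leq2N$. By (\ref{area}) with $F=1$ and invariance, $|\CM\setminus\mathcal G|\leq C/N$.

Let $z\in\mathcal G$ and $1\leq q\leq N$. For $0\leq i<q$, put
$$
A_i=c_i+\dots+c_{q-1},\qquad A_i'=c_{q-1}+\dots+c_{i+q-1}.
$$
By (\ref{redu}), $Y(i,i+q)^{-1}\leq C(c_i/A_i+c_{i+q-1}/A_i')$. Comparing the sums with integrals of $dt/t$, we obtain
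\be\label{shift}
\sum_{i=0}^{q-1}\frac1{Y(i,i+q)}\leq C\Big(1+\log\frac{A_0}{A_{q-1}}+\log\frac{A'_{q-1}}{A'_0}\Big)\leq C\log N .
\ee

Say that $z\in\CM$ is \emph{crowded} if $|x_l-x_0|_\T\leq3/K$ for some $0<|l|\leq N$. Let $\CM_q$ be the invariant set of points of $\CM$ whose rotation number $\omega$ is irrational and for which $q$ minimizes $|l\omega|_\T$ over $1\leq l\leq N$. By (M3), if $z\in\CM_q$ is crowded, then it is so with $l=q$ or $l=-q$. By invariance, these two cases have the same area, so we consider $l=q$.

Put $\Lambda=(K/N)^{1/2}$. Averaging over $q$ iterates and using (\ref{shift}), we find
$$
\big|\{z\in\CM_q\;;\;Y(0,q)<q/\Lambda\}\big|\leq|\CM_q\setminus\mathcal G|+C\Lambda^{-1}\log N\,|\CM_q| .
$$
On the other hand, (\ref{area}) gives
$$
\big|\{z\in\CM\;;\;Y(0,q)\geq q/\Lambda,\ |x_q-x_0|_\T\leq3/K\}\big|\leq C\Lambda/K .
$$
Summing over $q\leq N$, we see that the crowded points have area at most $C(N^{-1}+\Lambda^{-1}\log N)$. If $T^lz$ is not crowded and $1\leq l\leq N-1$, then $l\in D(z)$. So, by invariance and Markov's inequality, outside a set of the stated area we have
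$$
z\in\mathcal G\quad\mbox{and}\quad m:=\#D(z)\geq(N-1)/2 .
$$

For such a point, $\lambda(z)\geq0$ by minimality. To bound it from above, let $l_1<\dots<l_m$ be the elements of $D(z)$, and set
$$
\kappa=\frac{20\log N}m,\qquad F(i)=e^{-\kappa|i-m/2|}-e^{-\kappa m/2}.
$$
For $0\leq l\leq N$, put $h_l=F\big(\#(D(z)\cap[1,l])\big)$ and $\psi_l=\xi_lh_l$. Then $\psi_0=\psi_N=0$, and we extend $\psi$ by zero. Since $\xi$ solves the Jacobi equation, summation by parts gives
$$
Q(\psi)=\sum_{l=0}^{N-1}\xi_l\xi_{l+1}(h_{l+1}-h_l)^2\leq C\sum_{i=1}^m\xi_{l_i}^2\big(F(i)-F(i-1)\big)^2\leq C\kappa^2\sum_{i=1}^m\xi_{l_i}^2\big(F(i)^2+N^{-20}\big).
$$
We have $\xi_{l_i}\leq N^3$, while $\sum_{l\in D(z)}\psi_l^2=\sum_i\xi_{l_i}^2F(i)^2\geq c$. Hence $\lambda(z)\leq C\kappa^2$.
\end{proof}

\subsection{Using a random perturbation}

Let $s=r+1<7/2$ and $V_0\in C^s(\T)$. Fix $0<\vartheta<\min(1,\frac72-s)$. Take $\chi_2,\ch\chi_3\in C_0^\infty((-1,2))$ equal to $t$ and $t^2/2$, respectively, near $[0,1]$. For a large integer $K$, we set $N=\lfloor K^{1-\vartheta/2}\rfloor$ and $V=V_0+V_g$, where
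$$
V_g(x)=K^{-7/2+\vartheta}\sum_{i\in\Z}\big(g_i\,\chi_2(Kx-i)+g_i'\,\chi_3(Kx-i)\big).
$$
The coefficients are $K$-periodic in $i$, and they form a standard Gaussian vector $g\in\R^{2K}$. With probability tending to $1$, they are all bounded by $\log K$. On that event, $\|V_g\|_{C^s}\leq CK^{s-7/2+\vartheta}\log K\to0$, and Lemma \ref{lem-soft} holds with constants that depend only on $V_0$.

Fix $z\in\T^2$. The points $x_0,\dots,x_N$ are found by evaluating in turn the linear forms $g\mapsto V_g'(x_l)$, $0\leq l<N$, and each form is determined by the preceding values. By induction on $l$, it follows that, conditionally on these values, $g$ is a translate of the standard Gaussian vector of the common kernel $H$ of the forms. The set $D(z)$ is fixed by this conditioning.

Suppose that $D(z)\neq\emptyset$. For $l\in D(z)$, write $Kx_l=i_l+t_l$, with $i_l\in\Z$ and $0\leq t_l<1$. Let $e\in\R^{2K}$ be the vector whose coefficients $(g_{i_l},g_{i_l}')$ equal $(-t_l,1)$ for $l\in D(z)$, the others being zero. By the definition of $D(z)$, we have $V_e'(x_l)=0$ for all $0\leq l\leq N$. Moreover, $V_e''(x_l)$ equals $K^{-3/2+\vartheta}$ if $l\in D(z)$, and $0$ otherwise.

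Thus $e\in H$ and $|e|\leq\sqrt{2N}$. Replacing $g$ by $g+te$ leaves the orbit unchanged and adds $tK^{-3/2+\vartheta}$ to $\lambda(z)$. Integrating first in the direction of $e$, we see that (\ref{soft}) has probability at most
$$
C\,(N^{-1}\log N)^2\,N^{1/2}K^{3/2-\vartheta}\leq CK^{-\vartheta/4}(\log K)^2 .
$$
By Fubini's theorem, the set of points that satisfy (\ref{soft}) has an expected area that tends to $0$. In view of Lemma \ref{lem-soft}, there are therefore potentials $V$, arbitrarily close to $V_0$ in $C^s$, for which $|\CM(V)|$ is arbitrarily small.

Finally, if $V_j\to V$ in $C^2$, every limit of points of $\CM(V_j)$ belongs to $\CM(V)$. So $V\mapsto|\CM(V)|$ is upper semicontinuous. Each set $\{V\;;\;|\CM(V)|<1/j\}$ is thus open and dense in $C^s(\T)$. Baire's theorem and (M1) complete the proof of Theorem \ref{Th4}.

\appendix
\section{Appendix}

\subsection{Proof of Lemma 4.2}

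For $M\geq1$, the points $k\omega$ with $|k|\leq M$ are $\gamma(2M)^{-\tau}$-separated in $\T$. Hence
$$
\sum_{0<|k|\leq M}|k\omega|_\T^{-2}\leq C\gamma^{-2}M^{2\tau}.
$$
A dyadic summation then gives $\sum_{k\neq0}|k\omega|_\T^{-2}e^{-4\pi|k|\sigma}\leq C\gamma^{-2}\sigma^{-2\tau}$. By Parseval's identity on horizontal lines, $\sum_k|\widehat F_k|^2e^{4\pi|k|\rho}\leq2\|F\|_\rho^2$. Since $|\widehat G_k|\leq|\widehat F_k|/(4|k\omega|_\T)$, the Cauchy--Schwarz inequality gives the result. \hfill$\square$

\subsection{Proof of Lemma 4.4}

Since $u$ is real, it maps $\Pi_\rho$ into $\Pi_{3\mu}$, where $(H_\mu)$ applies. The second derivative of $\theta'\mapsto\pa_1S(u(\theta),u(\theta'))$ is $\pa_1\pa_2^2S\,(u')^2+\pa_1\pa_2S\,u''$, which is $\CO(M)$ on $\Pi_{\rho'}$. Taylor's formula at $\theta'=\theta+\omega$ gives
$$
u'(\theta)\,\pa_1S(u(\theta),u(\theta_+))=u'(\theta)\,\pa_1S(u(\theta),u(\theta+\omega))-a(\theta)d+\CO(M|d|^2).
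$$
In the same way,
$$
u'(\theta)\,\pa_2S(u(\theta_-),u(\theta))=u'(\theta)\,\pa_2S(u(\theta-\omega),u(\theta))+a(\theta-\omega)d_-+\CO(M|d_-|^2).
$$
Finally, $a'=\CO(M)$ on $\Pi_{\rho'}$, so $a(\theta-\omega)=a(\theta_-)+\CO(M|d_-|)$. Adding the two formulas, we obtain the lemma. \hfill$\square$

\end{document}
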